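# Integral Grothendieck–Riemann–Roch over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Grothendieck–Riemann–Roch formula holds integrally as soon as its denominators are cleared. The theorem applies to projective local complete intersection morphisms of arbitrary finite-dimensional noetherian schemes, in any characteristic, and to higher $K$-groups. More generally, every integral polynomial identity that follows formally from the rational formula is true integrally. The proof shows that the universal example has no torsion. For this we prove Hopkins's Wilson space hypothesis over $\operatorname{Spec}\mathbf Z$.

## 1. Results

Schemes are noetherian of finite dimension. We write $H^{a,b}(X)$ for the motivic cohomology of Elmanto–Morrow and Bouis [EM, Bo]. If $X$ is smooth over a field, then $H^{2n-i,n}(X)=\mathrm{CH}^n(X,i)$. For every $X$, we have $H^{2,1}(X)=\operatorname{Pic}(X)$.

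A *projective lci morphism* is a composite $f\colon X\to\mathbf P^r_Y\to Y$ of a regular closed immersion of constant codimension and the projection. Its virtual tangent bundle $T_f$ has rank $d$, the relative dimension. We write $f_!$ for the direct image in $K$-theory and $f_*$ for the direct image in motivic cohomology (§5). Between smooth varieties, $f_*$ is the usual pushforward of cycles.

The denominator of the $m$-th Todd polynomial is
$$T_m=\prod_p p^{\lfloor m/(p-1)\rfloor}.$$
Put $T_m=1$ for $m<0$. Note that $j!\mid T_j$ and $T_aT_b\mid T_{a+b}$ for $j,a,b\ge0$.

**Theorem A.** *Let $f\colon X\to Y$ be a projective lci morphism of relative dimension $d$. Let $n\ge0$ and $m=n+d$.*

1. *Let $\mu=\operatorname{lcm}(n!,T_m)$. For every $\alpha\in K_0(X)$ of constant rank,*
$$\mu\operatorname{ch}_n(f_!\alpha)=f_*\bigl(\mu\,[\operatorname{ch}(\alpha)\operatorname{Td}(T_f)]_m\bigr)\quad\text{in }H^{2n,n}(Y).$$
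2. *Let $i,n\ge1$ and $\mu=\operatorname{lcm}((n-1)!,T_{m-1})$. For every $\alpha\in K_i(X)$ the same formula holds in $H^{2n-i,n}(Y)$, where now $\operatorname{ch}_0=0$ and $\operatorname{ch}_j=(-1)^{j-1}c_j/(j-1)!$.*

Each side is to be expanded as a polynomial in Chern classes with integer coefficients. In (1), $\mu$ is the least positive integer for which both universal polynomials are integral.

Part (1) is a case of a general principle. Fix $d$ and integers $r_1,\dots,r_k$. Consider symbols $\alpha_a$ of rank $r_a$, a symbol $T$ of rank $d$, and $\Omega=T^\vee$. Form the polynomial rings
$$\mathcal C=\mathbf Z[c_j(\alpha_a),c_j(T)]_{j\ge1},\qquad \mathcal K=\mathbf Z[\lambda^j\alpha_a,\lambda^j\Omega]_{j\ge1}.$$
The first is graded, and the Chern character maps $\mathcal K$ to $\prod_m\mathcal C_m\otimes\mathbf Q$.

An *expression* is a polynomial with integer coefficients in two kinds of symbols:

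- $\kappa(P)$, for homogeneous $P\in\mathcal C$;
- $c_j\langle\Theta\rangle$, for $\Theta\in\mathcal K$ and $j\ge0$, where $c_0$ means the rank.

Its *value* on $(f,\alpha_1,\dots,\alpha_k)$ is obtained by substituting $f_*P(\alpha,T_f)$ and $c_j(f_!\Theta(\alpha,T_f^\vee))$ for these symbols.

Let $\mathcal U=\operatorname{Sym}_{\mathbf Q}\bigl(\bigoplus_{m\ge d}\mathcal C_m\otimes\mathbf Q\bigr)$. Send $\kappa(P)$ to the generator $P$ of $\mathcal U$, or to $0$ if $\deg P<d$. Send the $c_j\langle\Theta\rangle$ to the elements determined by Newton's identities from
$$\operatorname{ch}_n\langle\Theta\rangle=\kappa\bigl([\operatorname{ch}(\Theta)\operatorname{Td}(T)]_{n+d}\bigr).\tag{1.1}$$
An expression is a *formal consequence of Riemann–Roch* if its image in $\mathcal U$ is zero.

**Theorem B.** *An expression that is a formal consequence of Riemann–Roch has value zero in $\bigoplus_nH^{2n,n}(Y)$, for every projective lci morphism $f\colon X\to Y$ of relative dimension $d$ and all $\alpha_a\in K_0(X)$ of rank $r_a$.*

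For the second application below, let $P\in\mathcal C$ have degree $d+1$. Define $P^\gamma\in\mathcal K$ by replacing $c_j(\alpha_a)$ with $\gamma^j(\alpha_a-r_a)$ and $c_j(T)$ with $(-1)^j\gamma^j(\Omega-d)$. Put $I_f(P)=\det f_!(P^\gamma)$. If $f$ is flat and $P$ is a product of first Chern classes of line bundles, this is the Deligne pairing [Du].

**Corollary.** *Let $f$ and $\alpha$ be as in Theorem A(1).*

1. *If $d<0$ and $0<n<-2d$, no multiplier is needed:*
$$c_n(f_!\alpha)=(-1)^{n-1}f_*\bigl((n-1)!\,[\operatorname{ch}(\alpha)\operatorname{Td}(T_f)]_{n+d}\bigr).$$
2. *If $d\ge0$, then in $\operatorname{Pic}(Y)$*
$$(\det f_!\alpha)^{\otimes T_{d+1}}= I_f\bigl(T_{d+1}[\operatorname{ch}(\alpha)\operatorname{Td}(T)]_{d+1}\bigr).$$

Part (2) extends Mumford's formula for $\lambda^{\otimes12}$ to all relative dimensions and all bases. It is an equality of isomorphism classes; we do not construct a canonical isomorphism.

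These results rest on the following theorem. A motive is *pure Tate* if it is a direct sum of motives $\mathbf Z(j)[2j]$.

**Theorem C.** *For every $q\in\mathbf Z$, the motive of $\Omega^\infty\Sigma^{2q,q}\mathrm{MGL}$ is pure Tate over $\operatorname{Spec}\mathbf Z$, and also over every field.*

### Previous results

Integral formulas are classical for closed immersions (Jouanolou [J], and Gillet [Gi] for higher $K$-theory) and for étale covers (Fulton–MacPherson [FM]).

Pappas [P] treated projective morphisms of smooth quasi-projective varieties in characteristic zero, on $K_0$, with multiplier $T_{\max(m,n)}$. This equals our $\mu$ when $d\ge0$ and is a multiple of it when $d<0$. His proof uses resolution of singularities and weak factorization.

Navarro and Navarro [NN] proved the formula for smooth varieties over any field after inverting the primes $p\le\max(n,m+1)$. They also report formulas with explicit multipliers on $K_0$ over any field, and on higher $K$-groups after inverting the characteristic. Theorem A implies the main theorems of [P] and [NN].

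For determinants of cohomology in flat families, Eriksson and Freixas i Montplet [EF] construct a canonical Riemann–Roch isomorphism of $\mathbf Q$-line bundles.

Over a field, Theorem C is a conjecture of Hopkins [BEHKSY, Conjecture 1.6], modelled on a theorem of Wilson [W]. Bachmann and Hopkins cite in [BH] related work of theirs in characteristic zero, which I have not seen, and I claim no priority for Theorem C over fields. What we need is the statement over $\mathbf Z$. A related principle for operations on smooth varieties in characteristic zero is due to Vishik [Vi].

### Method

Every term of an expression is obtained by applying a cohomology operation to a single cobordism class. The value of the expression is therefore pulled back from an infinite loop space of algebraic cobordism. There it vanishes rationally, hence integrally by Theorem C.

To prove Theorem C we bound weights from both sides. The slice tower builds the motive from pieces $\mathbf Z(j)[2j+e]$ with $e\ge0$. The smoothness of the stack of finite lci schemes then excludes $e>0$.

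## 2. Notation and quoted results

We work in the stable motivic category $\mathrm{SH}(S)$. We write $\Sigma^q$ for $\Sigma^{2q,q}$ and $[1]$ for the simplicial shift. A spectrum $E$ has an underlying Nisnevich sheaf of spectra $\omega^\infty E$ and an underlying motivic space $\Omega^\infty E$. Its effective covers and slices are $f_jE$ and $s_jE$. These functors preserve colimits and are multiplicative [BHo, §13].

Let $H\mathbf Z$ be Spitzweck's spectrum [S2]. The motive of a space $V$ is the $H\mathbf Z$-module $M(V)=H\mathbf Z\wedge\Sigma^\infty_+V$. For $C\in D(\mathbf Z)$ put $C\{j\}=\mathbf Z(j)[2j]\otimes C$.

Call an $\mathrm{MGL}$-module *free* if it has the form $E=\bigoplus_\lambda\Sigma^{q_\lambda}\mathrm{MGL}$, with finitely many $q_\lambda$ below any bound. Call it *positive* if moreover all $q_\lambda\ge1$. Its Betti realization $E^{\rm top}$ is a sum of even suspensions of $\mathrm{MU}$. Let $L=\pi_{2*}\mathrm{MU}$ be the Lazard ring.

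We use the following results. Items (I1) and (I2) depend, at the characteristic, on the recent preprint of Bachmann–Hopkins.

**(I1) Slices.** Let $E$ be free, over $\mathbf Z$ or a prime field. Then $s_jE\simeq(\pi_{2j}E^{\rm top})\{j\}$, compatibly with the action of $L$ and with base change. Moreover $f_jE$ is built by colimits from the $\Sigma^i\mathrm{MGL}$ with $i\ge j$. By [S1], this follows from the Hopkins–Morel isomorphism, proved in [Ho] away from the characteristic and in [BH] over every base.

**(I2) Eilenberg–Mac Lane spaces.** Let $k$ be a prime field, $n\ge1$, and $K_n=\Omega^\infty\Sigma^nH\mathbf Z$.

- (a) $M(K_n)\otimes\mathbf Q\simeq\bigoplus_{a\ge0}\mathbf Q\{an\}$.
- (b) For each prime $\ell$, the reduced motive of $K_n$ modulo $\ell$ is a direct sum of objects $\mathbf F_\ell\{j\}[e]$ with $j\ge n$ and $e\ge0$.
- (c) If $k=\mathbf Q$, then $M(K_n)$ is a direct sum of compact objects.

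These come from the computation by symmetric powers in [Vo, HKØ], except for (b) with $\ell=\operatorname{char}k$, which comes from the computation in [BH].

**(I3) A geometric model.** Let $U$ be smooth over a perfect field. Then $\Omega^\infty(\mathrm{MGL}\wedge U_+)$ is the motivic group completion of the stack of finite syntomic schemes with a map to $U$, under disjoint union [EHKSY, Corollary 3.3.12 and §4.1].

**(I4) Topology.** Let $E$ be positive. The ring $H^*(\Omega^\infty E^{\rm top};\mathbf Z)$ is polynomial on generators of positive even degree, finitely many in each degree [W]. The integral homology is spanned by images of homology classes of finite products of complex projective spaces [RW].

**(I5) Singular schemes.** For a presheaf $F$ on smooth $\mathbf Z$-schemes, put $F^{\rm l}(X)=\operatorname{colim}_{X\to U}F(U)$, with $U$ smooth over $\mathbf Z$. Let $F^\sharp$ be the pro-cdh sheafification of $F^{\rm l}$, on schemes of finite type over any fixed base.

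- (a) If $R$ is a henselian local ring of a smooth scheme over a field, then $\mathbf Z(j)^{\rm l}(R)\to\mathbf Z(j)(R)$ is an equivalence [Bo, EM].
- (b) The sheaves $\mathbf Z(j)^\sharp$ compute $H^{*,j}$ [Bo], and $K^\sharp$ is nonconnective $K$-theory [KS].
- (c) Both theories satisfy the projective bundle formula, and send the blow-up square of a regular immersion to a cartesian square [Bo, Th].
- (d) The pro-cdh topos of a scheme has finite homotopy dimension [KS].

**(I6) The Chern character.** Over $\mathbf Z$ there is a multiplicative map $(\operatorname{ch}_n)\colon\mathrm{KGL}\to\prod_{n\in\mathbf Z}\Sigma^nH\mathbf Q$. It is compatible with Bott periodicity and induces the usual Chern character on $\Omega^\infty\mathrm{KGL}=\mathbf Z\times\mathrm{BGL}$ [R].

**Lemma 2.1.** *Let $E$ be free, over $\mathbf Z$ or a prime field. Then $E\simeq\lim_jE/f_jE$, and the sheaf $\omega^\infty f_jE$ is $\max(j,0)$-connective. In particular $\omega^\infty E$ is connective.*

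*Proof.* By (I1), $f_jE$ is $j$-connective in the homotopy $t$-structure. By the weak connectivity bound [SS, §3], the connectivity of its sections tends to infinity with $j$, uniformly on smooth schemes of bounded dimension. Applied to all $\Sigma^qE$, this gives the first claim. It also reduces the second to the slices. The complex $\mathbf Z(i)[2i]$ is zero for $i<0$ and locally $i$-connective for $i\ge0$ [Ge, Corollary 4.4]. ∎

## 3. The motive over a prime field

In this section we work with $H\mathbf Z$-modules over a prime field $k$. Connectivity refers to the homotopy $t$-structure, in which $\mathbf Z\{j\}$ is $j$-connective. An object that is $j$-connective for all $j$ is zero. The functors $f_j$ preserve connectivity [Ba, Proposition 4].

Let $\mathcal V_j$ be the class of objects that are $j$-effective and $j$-connective. It is closed under colimits and extensions, and $\mathcal V_i\otimes\mathcal V_j\subset\mathcal V_{i+j}$. Motives of spaces lie in $\mathcal V_0$.

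The functor $C\mapsto C\{j\}$ identifies $D(\mathbf Z)$ with the localizing subcategory generated by $\mathbf Z\{j\}$. Put
$$C_j(N)=\operatorname{map}(\mathbf Z\{j\},s_jN)\in D(\mathbf Z).$$
This functor preserves colimits.

Call an effective object $N$ *good* if, for all $j\ge0$:

- $f_jN\in\mathcal V_j$;
- $s_jN\simeq C_j(N)\{j\}$, and $C_j(N)$ is connective;
- $C_j(N)\otimes\mathbf Q$ is finite-dimensional and concentrated in degree $0$.

For good $N$ put $\chi(N)=\sum_j\dim(C_j(N)\otimes\mathbf Q)\,t^j$. The following facts are immediate from the exactness of $f_j$ and $s_j$.

**(G1)** Extensions of good objects are good, and $\chi$ is additive. If $N$ and $N'$ are good, so is $N\otimes s_jN'$.

**(G2)** Suppose that for each $j$ there is a map from $N$ to a good object, with fibre in $\mathcal V_j$. Then $N$ is good, and that map is an equivalence on slices below $j$.

**(G3)** A map of good objects that is an equivalence on all slices is an equivalence.

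By (G1) and (G2), tensor products of good objects are good and $\chi$ is multiplicative.

**Lemma 3.1.** *For $n\ge1$, the reduced motive $N$ of $K_n$ is good and lies in $\mathcal V_n$. Moreover $\chi(M(K_n))=(1-t^n)^{-1}$.*

*Proof.* Consider the cofibre sequence
$$N\otimes\mathbf Q/\mathbf Z[-1]\to N\to N\otimes\mathbf Q.$$
The object $N\otimes\mathbf Q/\mathbf Z$ is built from the $N/\ell$ by extensions and filtered colimits. By (I2), $N$ therefore lies in the localizing subcategory generated by the $\mathbf Z\{j\}$ with $j\ge n$. For the same reason $f_jN$ is $(j-1)$-connective and $C_j=C_j(N)$ is $(-1)$-connective. The group $A_j=H_{-1}(C_j)$ is divisible, since each $C_j/\ell$ is connective.

It suffices to show that all $A_j$ vanish. Then $f_jN$ is an extension of the $j$-connective objects $s_jN$ and $f_{j+1}N$, and the remaining assertions follow from (I2a).

Suppose $k=\mathbf Q$. A compact summand of $N$ lies in the thick subcategory generated by the $\mathbf Z\{j\}$, so its complexes $C_j$ are perfect. By (I2c), $A_j$ is a direct sum of finitely generated groups. Being divisible, it is zero.

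Suppose $k=\mathbf F_p$. The space $K_n$ is $n$-connective, hence so is $N$. As $f_{n+1}N$ is $n$-connective, so is $s_nN$, and thus $A_n=0$. Assume that $j>n$ is minimal with $A=A_j\neq0$. We make three observations.

First, the multiplication map $[a]\colon K_n\to K_n$ acts on $A$ as multiplication by $a$, for $a\ge1$. Indeed, for $b\ge2$ the complex $C_j(N^{\otimes b})$ is a finite extension of tensor products of complexes $C_i$ with $i<j$, so it is connective. Hence $H_{-1}C_j(M(K_n^a))=A^a$, and $[a]$ acts as the diagonal followed by the sum.

Second, there is a map $u\colon N\to A\{j\}[-1]$ that induces multiplication by an integer $e\ge1$ on $A$. The obstruction to extending $s_jN\to A\{j\}[-1]$ over $N/f_{j+1}N$ lies in $\operatorname{Hom}(N/f_jN,A\{j\})$. This group has finite exponent, because for $i<j$ the complex $\operatorname{map}(\mathbf Z\{i\},\mathbf Z\{j\})$ over $\mathbf F_p$ is a shift of $\mathbf Z/(p^{j-i}-1)$.

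Third, the absolute Frobenius is a natural endomorphism of smooth $\mathbf F_p$-schemes and commutes with finite correspondences. It induces a natural endomorphism of all motivic spaces, and it acts on $\mathbf Z(i)=\mathbf Z(1)^{\otimes i}$ as $p^i$. So it acts on $K_n$ as $[p^n]$, and it multiplies the cohomology class $u$ by $p^j$.

Together these give $e(p^j-p^n)A=0$. Since $A$ is divisible, $A=0$, a contradiction. ∎

**Proposition 3.2.** *Let $E$ be positive and $W=\Omega^\infty E$. Then $M(W)$ is good, and $C_j(M(W))$ has the same rational rank as $H_{2j}(\Omega^\infty E^{\rm top})$.*

*Proof.* Put $W_{<j}=\Omega^\infty(E/f_jE)$, so that $W_{<1}$ is a point. Let $e_j$ be the rank of $\pi_{2j}E^{\rm top}$. The sheaves involved are connective, so $W_{<j}$ is the homotopy quotient of $W_{<j+1}$ by the group $\Omega^\infty s_jE=K_j^{e_j}$. With $N=M(W_{<j+1})$ and $R=M(K_j^{e_j})$, this gives
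$$M(W_{<j})\simeq N\otimes_R\mathbf Z.$$

The algebra $R$ is good by Lemma 3.1. Each $f_iR$ is an $R$-module, and $R$ acts on $s_iR$ through the augmentation $R\to s_0R=\mathbf Z$. Hence $N\otimes_R(R/f_iR)$ is a finite extension of the objects
$$N\otimes_Rs_aR\simeq M(W_{<j})\otimes s_aR\qquad(a<i).$$
The bar construction shows that $N\otimes_Rf_iR\in\mathcal V_i$. By (G1), (G2) and induction on $j$, the object $N$ is good and
$$\chi(N)=\chi(M(W_{<j}))\,(1-t^j)^{-e_j}.$$
Since $f_1R=f_jR$, the fibre of $M(W_{<j+1})\to M(W_{<j})$ lies in $\mathcal V_j$.

Let $F_j$ be the fibre of $M(W)\to M(W_{<j})$. The same bar construction, for the $j$-connective group $\Omega^\infty f_jE$, shows that $F_j$ is $j$-connective. For $i>j$, the cofibre of $F_i\to F_j$ is $j$-effective by the previous paragraph. So $F_j/f_jF_j\simeq F_i/f_jF_i$, which is $i$-connective. Letting $i$ grow shows that this object is zero. Thus $F_j\in\mathcal V_j$.

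By (G2), $M(W)$ is good, with $\chi=\prod_j(1-t^j)^{-e_j}$. This is the rational Poincaré series of $\Omega^\infty E^{\rm top}$, with $t$ in degree $2$. ∎

Let $\mathcal S$ be the smallest class that contains the motives of smooth schemes and is closed under filtered colimits and retracts. It is closed under sums and tensor products. Every map from a compact object to an object of $\mathcal S$ factors through the motive of a smooth scheme.

**Lemma 3.3.** *If $E$ is positive, then $M(\Omega^\infty E)\in\mathcal S$.*

*Proof.* The space $\Omega^\infty E$ is a filtered colimit of finite products of spaces $\Omega^\infty\Sigma^q\mathrm{MGL}$. Each of these is a retract of $\Omega^\infty(\mathrm{MGL}\wedge\mathbf P^q_+)$. By (I3), it suffices to treat the group completion of the stack $\mathcal M$ of finite syntomic schemes with a map to $\mathbf P^q$.

The degree $e$ part of $\mathcal M$ is a quotient $[H_e/\mathrm{GL}_e]$. The scheme $H_e$ is smooth, since finite lci schemes and their maps to $\mathbf P^q$ are unobstructed. Motivically, this quotient is the colimit of the associated $H_e$-bundles over finite Grassmannians. So $M(\mathcal M)\in\mathcal S$.

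Let $x\in\mathcal M(k)$ be the point $o=(1:\dots:1)$. The motive of the localized monoid $\mathcal M[x^{-1}]$ is the telescope of $x$ on $M(\mathcal M)$, so it lies in $\mathcal S$. It remains to show that $\mathcal M[x^{-1}]$ is motivically a group. We adapt the argument of [BEHKSY].

Motivic localization is surjective on the sheaf $\pi_0$. So it suffices to invert a section $Z\to\mathbf P^q$ over a henselian local ring $R$, and we may assume that $Z$ is local. Its image then lies in a standard affine chart, so the map is $\mathbf A^1$-homotopic to the constant map $o$.

Embed $Z$ in $\mathbf A^s_R$, with ideal $I$. Choose $g_1,\dots,g_s\in I$ lifting a basis of $I/I^2$. Choose monic polynomials $p_i(x_i)\in I^2$ of degree $D_i>\deg g_i$. The equations $p_i+tg_i=0$ define a finite syntomic family over $\mathbf A^1_R$. Its fibre at $t=1$ has the form $Z\sqcup Z'$, because the $p_i+g_i$ generate $I/I^2$.

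The fibre at $t=0$ is a product of schemes, each defined by one monic polynomial. Any two monic polynomials of the same degree are joined by a line. Using $x^{D-1}(x-1)$ and induction on $D$, each factor is homotopic to a trivial cover. Thus $[Z]+[Z']=(\prod_i D_i)\,x$, and $[Z]$ is invertible. ∎

**Proposition 3.4.** *If $N\in\mathcal S$ is good, then each $C_j=C_j(N)$ is a torsion-free group in degree $0$, and $N\simeq\bigoplus_jC_j\{j\}$.*

*Proof.* Assume inductively that $N/f_jN\simeq\bigoplus_{i<j}C_i\{i\}$, with each $C_i$ in degree $0$. For $i<j$, the complex $\operatorname{map}(\mathbf Z\{i\},C_j\{j\})$ is $1$-connective, since $H^{a,b}(k)=0$ for $a>b$. As $C_i$ has a free resolution of length one, we get
$$\operatorname{Hom}(C_i\{i\},C_j\{j\}[1])=0.$$
Therefore $N/f_{j+1}N\simeq N/f_jN\oplus C_j\{j\}$.

Suppose that $H_e(C_j\otimes\Lambda)\ne0$ for some $e>0$ and some prime field $\Lambda$. The splitting gives a map $u\colon N\to\Lambda\{j\}[e]$ such that $C_j(u)\otimes\Lambda$ is nonzero on $H_e$. But $H^{2j+e,j}(U;\Lambda)=0$ for smooth $U$, so $u$ vanishes on every compact object mapping to $N$. Since $N$ is a filtered colimit of compact objects and $C_j$ preserves colimits, $C_j(u)\otimes\Lambda$ is zero on homology. This is a contradiction.

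So $C_j$ is connective and each $C_j\otimes\Lambda$ is concentrated in degree $0$. This forces $C_j$ to be a torsion-free group in degree $0$, which completes the induction.

Finally, $N\simeq\lim_jN/f_jN\simeq\prod_jC_j\{j\}$. The product equals the sum because $C_j\{j\}$ is $j$-connective. ∎

## 4. The motive over the integers

From now on, spectra and motivic spaces are over $\mathbf Z$.

**Lemma 4.1.** *Let $E$ be free and let $s\colon\operatorname{Spec}k\to\operatorname{Spec}\mathbf Z$, with $k$ a prime field. Then $s^*\Omega^\infty E\simeq\Omega^\infty s^*E$.*

*Proof.* Let $s^{-1}$ be the pullback of Nisnevich sheaves on the smooth sites. The map $s^{-1}\omega^\infty F\to\omega^\infty s^*F$ is an equivalence for $F=\Sigma^jH\mathbf Z$, by (I5a). Hence it is one for $F=E/f_jE$. For $F=f_jE$, both sides are $j$-connective by Lemma 2.1. So it is an equivalence for $F=E$.

The functor $s^{-1}$ preserves colimits and finite products. It therefore commutes with taking the underlying space of a connective sheaf of spectra. ∎

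Recall that $H^{2j+1,j}(\operatorname{Spec}\mathbf Z)=0$ for all $j$, and that $H^{2j,j}(\operatorname{Spec}\mathbf Z)=0$ for $j\ne0$. So the homotopy category of pure Tate motives over $\mathbf Z$ is the category of graded free abelian groups. In particular, retracts of pure Tate motives are pure Tate.

**Proposition 4.2.** *Let $E$ be positive and $W=\Omega^\infty E$. Then*
$$M(W)\simeq\bigoplus_jH_{2j}(\Omega^\infty E^{\rm top})\{j\},$$
*and there is a ring isomorphism $H^{2*,*}(W)\cong H^{2*}(\Omega^\infty E^{\rm top})$.*

*Proof.* Write $H_{2j}=H_{2j}(\Omega^\infty E^{\rm top})$ and $P=\bigoplus_jH_{2j}\{j\}$.

Let $U$ be a product of projective spaces over $\mathbf Z$. By the projective bundle formula, every map $U(\mathbf C)\to\Omega^\infty E^{\rm top}$ comes from a map $U\to W$. Likewise, every class in $H_{2j}(U(\mathbf C))$ comes from a map $\mathbf Z\{j\}\to M(U)$. By (I4), we obtain a map
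$$\varphi\colon P\to M(W)$$
whose Betti realization, followed by the natural map $W(\mathbf C)\to\Omega^\infty E^{\rm top}$, induces the identity of each $H_{2j}$.

Pullback to the residue fields of $\mathbf Z$ is conservative [BHo, Proposition B.3]. So it suffices to show that $\varphi$ is an equivalence over each prime field $k$. By Lemma 4.1 and §3,
$$M(W)_k\simeq\bigoplus_jC_j\{j\},$$
where $C_j$ is torsion-free of the same finite rank as $H_{2j}$. A split injection between such groups is bijective. By (G3), it is therefore enough to show that $H_{2j}\to C_j$ is split injective.

For $k=\mathbf Q$ we have $C_j=H_{2j}(W(\mathbf C))$, and the splitting holds by construction.

For $k=\mathbf F_p$ we specialize, following an idea of Frankland and Spitzweck [FS]. Let $\iota$ and $\eta$ be the closed and generic points of $\operatorname{Spec}\mathbf Z_{(p)}$. Purity gives $\iota^!H\mathbf Z\simeq\mathbf Z\{-1\}$ [S2, §7]. The map $\iota^!H\mathbf Z\to\iota^*H\mathbf Z$ is an element of $H^{2,1}(\mathbf F_p)=0$. By the localization sequence, $\iota^*H\mathbf Z\to\iota^*\eta_*H\mathbf Z$ is a split monomorphism of modules.

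Since $\eta_*$ commutes with sums and Tate twists, $\iota^*P\to\iota^*\eta_*\eta^*P$ is also a split monomorphism. As $\eta^*\varphi$ is an equivalence, this map factors as
$$\iota^*P\xrightarrow{\iota^*\varphi}\iota^*M(W)\to\iota^*\eta_*\eta^*M(W)\simeq\iota^*\eta_*\eta^*P.$$
So $\iota^*\varphi$ is a split monomorphism, as required.

Thus $\varphi$ is an equivalence. It follows that the ring maps $H^{2*,*}(W)\to H^{2*}(W(\mathbf C))\leftarrow H^{2*}(\Omega^\infty E^{\rm top})$ are both bijective. ∎

**Lemma 4.3.** *If $E$ is free, then $\Omega^\infty E$ is a pointed retract of $\mathbf Z^a\times\Omega^\infty E'$, for some $a\ge0$ and some positive $E'$.*

*Proof.* Put $W_q=\Omega^\infty\Sigma^q\mathrm{MGL}$. The map $W_1\to\Omega^\infty\Sigma H\mathbf Z\simeq\mathbf P^\infty$ has a section, the first Chern class. Hence
$$W_1\simeq\mathbf P^\infty\times F,\qquad F=\Omega^\infty\Sigma f_1\mathrm{MGL}.$$
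By Proposition 4.2, $H^{2j+1,j}(F)=0$ for all $j$.

Polynomial generators of $L$ define a map
$$E_2=\bigoplus_{i\ge1}\Sigma^{i+1}\mathrm{MGL}\longrightarrow\Sigma f_1\mathrm{MGL},$$
which is split surjective on slices by (I1). Let $G$ be its fibre. Each $s_jG$ is a finite sum of copies of $\mathbf Z\{j\}$, and $G\simeq\lim G/f_jG$ by Lemma 2.1.

We have $[\Sigma^\infty F,s_jG[1]]=0$ for all $j$. So the groups $[\Sigma^\infty F,(G/f_jG)[1]]$ vanish, and the tower $[\Sigma^\infty F,G/f_jG]$ has surjective transition maps. The Milnor sequence gives $[\Sigma^\infty F,G[1]]=0$. Hence the counit $\Sigma^\infty F\to\Sigma f_1\mathrm{MGL}$ lifts to $E_2$. This exhibits $F$ as a pointed retract of $\Omega^\infty E_2$.

Now let $q\le0$ and take $\mathbf P^1$-loops $1-q$ times. The first loop space of $\mathbf P^\infty$ is $\mathbf Z$, and the higher ones are points. So $W_q$ is a pointed retract of $\mathbf Z\times\Omega^\infty\Sigma^{q-1}E_2$. All summands of $\Sigma^{q-1}E_2$ have degree at least $q+1$. The lemma follows by descending induction on the lowest degree of a summand of $E$. ∎

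**Proof of Theorem C.** By Proposition 4.2 and Lemma 4.3, $M(\Omega^\infty E)$ is pure Tate over $\mathbf Z$ for every free $E$. Lemma 4.1 gives the result over prime fields. Essentially smooth base change gives it over all fields. ∎

In particular, for every free $E$ and every $n$,
$$H^{2n,n}(\Omega^\infty E;\mathbf Z)\longrightarrow H^{2n,n}(\Omega^\infty E;\mathbf Q)\quad\text{is injective.}\tag{4.1}$$

## 5. Direct images on arbitrary schemes

For $E\in\mathrm{SH}(\mathbf Z)$ and a scheme $X$, put
$$E^q_i(X)=\pi_i\bigl((\omega^\infty\Sigma^qE)^\sharp(X)\bigr),\qquad E(X)=\bigoplus_{q,i}E^q_i(X).$$
Maps and pairings of spectra induce maps and pairings of these groups. By (I5b), they are $H^{2q-i,q}(X)$ for $E=H\mathbf Z$ and $K_i(X)$ for $E=\mathrm{KGL}$.

In this section $E$ is free, $H\mathbf Z$, or $\mathrm{KGL}$. Then $\omega^\infty\Sigma^qE$ is connective. Since $\sharp$ preserves colimits and finite products,
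$$E^q_i(X)=\pi_i\bigl((\Omega^\infty\Sigma^qE)^\sharp(X)\bigr)\qquad(i\ge0).\tag{5.1}$$
Consequently, maps of motivic spaces over $\mathbf Z$ act on these groups for every $X$, and identities between such maps persist. For $i>0$ we use pointed maps.

In particular we obtain Chern classes on $K_i(X)$ with their usual properties. We orient $\mathrm{KGL}$ by $c_1(\mathcal L)=1-\mathcal L^\vee$.

**Lemma 5.1.** *The theory $E(-)$ satisfies the projective bundle formula and has Mayer–Vietoris sequences for blow-ups along regular immersions.*

*Proof.* By (I5c) we may assume that $E$ is free. Both statements hold for the slices of $E$, hence for $E/f_jE$. By Lemma 2.1 and (I5d), the connectivity of $(\omega^\infty\Sigma^qf_jE)^\sharp(X)$ tends to infinity with $j$. So both hold for $E$. ∎

Gysin maps without $\mathbf A^1$-invariance were constructed by Tang [Ta]. We give a direct construction for our theories.

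Let $i\colon Z\to X$ be a regular immersion, with normal bundle $N$ of rank $c$. Put
$$\tilde X=\mathrm{Bl}_ZX,\qquad D=\mathrm{Bl}_{Z\times0}(X\times\mathbf P^1).$$
The scheme $D$ contains $X\times\infty$, $\tilde X$, and the bundle of lines $\mathbf P(N\oplus1)$. The last two meet in $\mathbf P(N)$. The Thom class $\operatorname{th}(N)=c_c(N(1))$ on $\mathbf P(N\oplus1)$ vanishes on $\mathbf P(N)$.

**Lemma 5.2.** *For $z\in E(Z)$ there is $b\in E(D)$ with $b|_{\tilde X}=0$ and $b|_{\mathbf P(N\oplus1)}=\operatorname{th}(N)z$. The class $i_*z:=b|_{X\times\infty}$ depends only on $z$.*

*Proof.* By the projective bundle formula, a class on $X\times\mathbf P^1$ has the same restriction to $X\times0$ and $X\times\infty$.

We first show that the Mayer–Vietoris boundary $\partial$ vanishes. A class $e$ on $\mathbf P(N)$ extends to a class $e'$ on $\mathbf P(N\oplus1)$. The class $\partial e'$ on $X\times\mathbf P^1$ vanishes on $D$, hence on $X\times\infty$. So its restriction $\partial e$ to $X\times0$ is zero. Thus
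$$0\to E(X)\to E(\tilde X)\oplus E(Z)\to E(\mathbf P(N))\to0\tag{5.2}$$
is exact for every regular immersion.

Apply this to $Z\times0\subset X\times\mathbf P^1$. We find $b\in E(D)$ and $z'\in E(Z)$ with $b|_{\mathbf P(N\oplus1)}=\operatorname{th}(N)z+z'$. Then $b|_{\mathbf P(N)}=z'$. By (5.2), some $x\in E(X)$ restricts to $b|_{\tilde X}$ and to $z'$. The class $b-x$ has the required properties.

If $b$ vanishes on both $\tilde X$ and $\mathbf P(N\oplus1)$, it comes from a class $y$ on $X\times\mathbf P^1$ that vanishes on $Z\times0$. By (5.2), $y|_{X\times0}=0$. Hence $b|_{X\times\infty}=0$. ∎

The maps $i_*$ have the following properties.

**(a)** They satisfy the projection formula, and they commute with base changes under which $i$ stays regular of the same codimension. Both facts follow from the characterization in Lemma 5.2.

**(b)** If $Z$ is the zero scheme of a regular section of a bundle $V$, then $i_*1=c_c(V)$. To see this, take $b=c_c(V(-\mathcal E))$, where $\mathcal E\subset D$ is the exceptional divisor.

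**(c)** If $j\colon X\to X'$ is another regular immersion, then $(ji)_*=j_*i_*$. Indeed, push $b$ forward along the regular immersion $D\to\mathrm{Bl}_{Z\times0}(X'\times\mathbf P^1)$. By (a), the result vanishes on $\mathrm{Bl}_ZX'$ and restricts to $j_*i_*z$ at infinity. By (a), (b) and the Whitney formula, it restricts to $\operatorname{th}(N_{Z/X'})z$ on the exceptional divisor.

For $\pi\colon\mathbf P^r_Y\to Y$, put $h=c_1(\mathcal O(1))$ and define
$$\pi_*(yh^a)=y\,[\mathbf P^{r-a}]\qquad(y\in E(Y),\ 0\le a\le r).$$
This is the linear extension of the usual pushforward for $\mathbf P^r_{\mathbf Z}$. If $\sigma$ is a section of $\pi$, then $\pi_*\sigma_*=\mathrm{id}$. Indeed, (a) and (b) reduce this to the standard identity for the diagonal of $\mathbf P^r_{\mathbf Z}$.

For $f=\pi i$, put $f_*=\pi_*i_*$. This is independent of the factorization. Given embeddings $i_1$ and $i_2$ in projective spaces $P_1$ and $P_2$ over $Y$, factor $(i_1,i_2)$ through the section $X\to X\times_YP_2$. The properties above give $\mathrm{pr}_{1*}(i_1,i_2)_*=i_{1*}$, and symmetrically for $i_2$. The two iterated pushforwards from $P_1\times_YP_2$ to $Y$ agree.

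In $K$-theory, $f_*=f_!$. For $i$, take as $b$ the direct image of $z$ along $Z\times\mathbf P^1\to D$, and use Tor-independent base change. For $\pi$, use $\chi(\mathbf P^a,\mathcal O)=1$. The same argument identifies $f_*$ with the usual pushforward on higher Chow groups of smooth varieties.

### Stable operations

Let $B=\mathrm{BGL}^k$ with $k\ge0$, and let $E=\mathrm{MGL}\wedge B_+$. This is a free module. Let $A$ be $H\mathbf Z$ or $\mathrm{KGL}$.

Let $c_{\mathbf b}=\sum_Jc_J\mathbf b^J$ be the multiplicative characteristic class in $A$ of the series $1+b_1x+b_2x^2+\cdots$. The $c_J$ form a basis of the polynomial ring $\mathbf Z[c_1,c_2,\dots]$. Under the Thom isomorphism, $c_J$ corresponds to a Landweber–Novikov operation $S_J\colon\mathrm{MGL}\to\Sigma^{|J|}A$.

For $\theta\in A^{2q,q}(B)$, put
$$S=\sum_JS_J\,\mathbf b^J,\qquad S_\theta=\sum_J(S_J\wedge\theta)\,\mathbf b^J.$$
For $x\in\mathrm{MGL}(X)$, $y\in E(X)$ and a bundle $V$ of rank $c$, we have
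$$S_\theta(xy)=S(x)S_\theta(y),\qquad S(c_c(V))=c_c(V)\,c_{\mathbf b}(V).$$
These are identities of maps over $\mathbf Z$, so they hold on all schemes.

**Proposition 5.3.** *For $y\in E(X)$ we have $S_\theta(f_*y)=f_*\bigl(c_{\mathbf b}(-T_f)\,S_\theta(y)\bigr)$.*

*Proof.* On $\mathbf P(N\oplus1)$ we have $\operatorname{th}(N)\,c_1(\mathcal O(1))=0$. Therefore $S(\operatorname{th}(N))=\operatorname{th}(N)c_{\mathbf b}(N)$. Applying $S_\theta$ to the class $b$ of Lemma 5.2 proves the formula for a regular immersion.

For $\pi$, linearity reduces the formula to the classes $h^a$ on $\mathbf P^r_{\mathbf Z}$. There it is the usual Riemann–Roch theorem for a multiplicative operation [De]. The projection formula combines the two cases. ∎

Let $\nu$ denote a universal stable bundle. To a homogeneous finite sum $Q=\sum_J\theta_J\,c_J(\nu)$ of degree $q$, with $\theta_J\in A^{2*,*}(B)$, attach the map
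$$\widehat Q=\sum_JS_J\wedge\theta_J\colon E\to\Sigma^qA.$$
It is the image of $Q$ under the Thom isomorphism. For $A=\mathrm{KGL}$ we ignore degrees, using Bott periodicity.

## 6. Proofs of the Riemann–Roch theorems

**Proof of Theorem B.** Take $B=\mathrm{BGL}^k$ and $E=\mathrm{MGL}\wedge B_+$, and put
$$W=\Omega^\infty\Sigma^{-d}E.$$
Regard the $\alpha_a-r_a$ as the universal classes on $B$, and put $\nu=-T$.

Each $P\in\mathcal C_m$ then gives a map $\widehat P\colon E\to\Sigma^mH\mathbf Z$, hence a class $\kappa(P)\in H^{2(m-d),m-d}(W)$. This class is zero if $m<d$.

The $K$-theoretic Chern classes of $T$ are $(-1)^j\gamma^j(\Omega-d)$. So each $\Theta\in\mathcal K$ is a polynomial in the $K$-theoretic Chern classes of $\nu$, with coefficients in $\mathrm{KGL}^{0,0}(B)$. It gives a map $\widehat\Theta\colon E\to\mathrm{KGL}$, hence a map $W\to\mathbf Z\times\mathrm{BGL}$, hence classes $c_j\langle\Theta\rangle\in H^{2j,j}(W)$.

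Thus every expression $\Phi$ has a universal value $\Phi_W\in H^{2*,*}(W)$.

*Step 1: the universal value vanishes.* The Chern character of the $K$-theoretic Thom class of a bundle $V$ is the motivic Thom class times $\operatorname{Td}(V)^{-1}$. By (I6) and the Thom isomorphism,
$$\operatorname{ch}_m\circ\,\widehat\Theta=\bigl([\operatorname{ch}(\Theta)\operatorname{Td}(T)]_m\bigr)^{\wedge}\colon E\to\Sigma^mH\mathbf Q.\tag{6.1}$$
Take $m=n+d$ and apply $\Omega^\infty\Sigma^{-d}$. We find that (1.1) holds in $H^{2*,*}(W;\mathbf Q)$. Hence the rational universal value factors through $\mathcal U$. If $\Phi$ is a formal consequence of Riemann–Roch, then $\Phi_W$ vanishes rationally. By (4.1), $\Phi_W=0$.

*Step 2: every value is a pullback of the universal one.* Given $f$ and the $\alpha_a$, the classes $\alpha_a-r_a$ define a section of $B^\sharp$ over $X$. The unit $B\to\Omega^\infty E$ sends it to a class $[\alpha]\in E^0_0(X)$, and $S_\theta[\alpha]=\theta(\alpha)$. Put
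$$w=f_*[\alpha]\in E^{-d}_0(Y).$$
Proposition 5.3 gives
$$\widehat P(w)=f_*P(\alpha,T_f),\qquad\widehat\Theta(w)=f_!\Theta(\alpha,T_f^\vee).$$
By (5.1), $w$ is a section of $W^\sharp$ over $Y$. The value of $\Phi$ on $(f,\alpha)$ is therefore the pullback of $\Phi_W$ along $w$, which is zero. ∎

**Proof of Theorem A(1).** The difference of the two sides is the value of an expression with integer coefficients. This expression vanishes in $\mathcal U$ by (1.1). ∎

**Proof of the Corollary.** For (1), note that $c_j\langle\alpha\rangle=0$ in $\mathcal U$ for $0<j<-d$. For $n<-2d$, Newton's identity therefore reads
$$c_n\langle\alpha\rangle=(-1)^{n-1}(n-1)!\operatorname{ch}_n\langle\alpha\rangle.$$
It remains to check that the right side of the asserted formula is integral. Put $m=n+d$; we may assume $m\ge0$. Then $2m\le n-1$. Also $T_m\mid(2m)!$, because $\lfloor m/(p-1)\rfloor\le\lfloor2m/p\rfloor$. So $T_m\mid(n-1)!$, and Theorem B applies.

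For (2), if $P$ has degree $d+1$, then $\operatorname{ch}(P^\gamma)$ equals $P$ plus terms of higher degree. Hence $c_1\langle P^\gamma\rangle=\kappa(P)$ in $\mathcal U$. By Theorem B, $I_f(P)=f_*P$ in $\operatorname{Pic}(Y)$. Now apply Theorem A(1) with $n=1$. ∎

For higher $K$-groups we take $k=0$, so that $E=\mathrm{MGL}$. Let $\rho\colon\mathrm{MGL}\to\mathrm{KGL}$ be the orientation. Let $\tau_j\colon\mathrm{MGL}\to\Sigma^jH\mathbf Z$ be the operation attached to the integral polynomial $T_j\operatorname{Td}_j(-\nu)$, with $\tau_j=0$ for $j<0$. By (6.1), $\operatorname{ch}_j\circ\rho=\tau_j/T_j$ rationally.

**Lemma 6.1.** *Let $i,n\ge1$, $q\in\mathbf Z$ and $y\in\mathrm{MGL}^q_i(X)$. If $\mu$ is a common multiple of $(n-1)!$ and $T_{n-q}$, then*
$$(-1)^{n-1}\frac{\mu}{(n-1)!}\,c_n(\rho y)=\frac{\mu}{T_{n-q}}\,\tau_{n-q}(y).$$

*Proof.* Let $\delta\in H^{2n,n}(W_q)$ be the difference of the two operations, where $W_q=\Omega^\infty\Sigma^q\mathrm{MGL}$. Write $\mathfrak s_n=n!\operatorname{ch}_n$ for the integral Newton polynomial. The identity
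$$\frac{\mu}{(n-1)!}\,\mathfrak s_n\circ\rho=n\,\frac{\mu}{T_{n-q}}\,\tau_{n-q}$$
holds rationally on $W_q$, hence integrally by (4.1). Now $\mathfrak s_n\equiv(-1)^{n-1}nc_n$ modulo products of Chern classes of positive degree. So $n\delta$ is decomposable.

By Lemma 4.3, $W_q$ is a pointed retract of $\mathbf Z^a\times W'$, where $W'=\Omega^\infty E'$ and $E'$ is positive. By Proposition 4.2 and (I4), $H^{2*,*}(W')$ is a polynomial ring. Its group of indecomposables is therefore torsion-free, and the pullback of $\delta$ to $\{0\}\times W'$ is decomposable.

A product of two pointed cohomology classes induces zero on $\pi_i$ for $i>0$, because the reduced diagonal of $S^i$ is null. The discrete factor $\mathbf Z^a$ does not contribute to $\pi_i$. Hence $\delta(y)=0$. ∎

**Proof of Theorem A(2).** Put $y=-c_1^{\rm MGL}(\alpha^\vee)\in\mathrm{MGL}^1_i(X)$. In $K$-theory we have the universal identity $c_1(V^\vee)=\operatorname{rk}V-V$, so $\rho y=\alpha$. Hence $f_!\alpha=\rho(f_*y)$, with $f_*y\in\mathrm{MGL}^{1-d}_i(Y)$. Lemma 6.1 with $q=1-d$ gives
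$$\mu\operatorname{ch}_n(f_!\alpha)=\frac{\mu}{T_{m-1}}\,\tau_{m-1}(f_*y).$$
Proposition 5.3 and the multiplicativity of the Todd series give
$$\tau_{m-1}(f_*y)=\sum_{j=1}^m\frac{T_{m-1}}{T_{j-1}T_{m-j}}\,f_*\Bigl(\tau_{j-1}(y)\cdot(T_{m-j}\operatorname{Td}_{m-j})(T_f)\Bigr).$$
Finally, Lemma 6.1 with $q=1$ gives
$$\tau_{j-1}(y)=(-1)^{j-1}\frac{T_{j-1}}{(j-1)!}\,c_j(\alpha).$$
All the displayed ratios are integers. Substituting the last two identities into the first proves the formula. ∎
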